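# The total curvature inequality in four-dimensional Cartan–Hadamard manifolds and in symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the total Gauss–Kronecker curvature of a convex hypersurface in a four-dimensional Cartan–Hadamard manifold is at least the volume of the unit 3-sphere. This settles the problem of Willmore–Saleemi and Gromov in its first open dimension. We also prove the sharp inequality in every dimension for all Cartan–Hadamard symmetric spaces, and for a class containing all conformally flat and all sufficiently pinched Cartan–Hadamard manifolds. The Chern–Lashof inequality follows in the same spaces.

## 1. Introduction

Let $M^n$, $n\ge2$, be a *Cartan–Hadamard manifold*: complete, simply connected, and of sectional curvature $K\le0$. A *convex hypersurface* $\Gamma\subset M$ is the boundary of a compact convex set with nonempty interior. We take $\Gamma$ to be $C^{1,1}$, with outward unit normal $\nu$. A problem going back to Willmore–Saleemi [20] and Gromov [3] asks whether
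$$\mathcal G(\Gamma):=\int_\Gamma\det(\nabla\nu)\ \ge\ |\mathbb S^{n-1}|.\tag{1}$$
Small geodesic spheres show that the constant cannot be increased.

### Previous results

For $n\le3$, inequality (1) follows from the Gauss–Bonnet theorem. For $n\ge4$ it was known in the following cases:

- in hyperbolic space (Borbély [4]), and for geodesic spheres (see Ghomi–Spruck [11]);
- when the curvature is constant near $\Gamma$ (Ghomi–Stavroulakis [12]);
- when the curvature tensor has nullity at least $n-3$ (Ghomi [9]);
- when $-b^2\le K\le-a^2<0$ and $\operatorname{diam}\Gamma\le\delta_na/b^2$ (Ghomi [10]);
- when $n=4,5$ and $-b^2\le K\le-\lambda_nb^2$, where $\lambda_4=1/\sqrt3$ and $\lambda_5=(1+\sqrt{113})/14$ (Ghomi [10]).

For symmetric spaces, Li, Lin and Xu [14] obtained a lower bound that depends on the diameter of $\Gamma$.

Inequality (1) implies the Euclidean isoperimetric inequality in $M$ [11]. The latter was recently proved for $n\le9$ by Chen, Ghomi and Wang [5], and a preprint [18] treats all dimensions. It is not known to imply (1).

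### New results

**Theorem A.** *Inequality (1) holds in every Cartan–Hadamard manifold of dimension four.*

We say that a manifold satisfies **(D)** if at each point there are finitely many tangent vectors $v_a,w_a$ such that, for all $X,Y$,
$$\langle R(X,Y)Y,X\rangle=-\sum_a\langle v_a\wedge w_a,X\wedge Y\rangle^2 .$$
This is the nonpositive counterpart of Petrunin's cosectional curvature condition [19].

**Theorem B.** *Inequality (1) holds in $M=M_1\times M_2$ whenever $M_1$ is a Cartan–Hadamard symmetric space and $M_2$ is a Cartan–Hadamard manifold satisfying (D). The dimensions are arbitrary, and either factor may be a point.*

Condition (D) is preserved by products. It holds if $K\le0$ and the curvature operator is diagonal in a basis $e_i\wedge e_j$ with $(e_i)$ orthonormal. This covers dimension at most three, nullity at least $n-3$, and conformally flat metrics.

It also holds under pointwise pinching $-b(x)\le K\le-\mu_nb(x)$, for some $\mu_n<1$. Indeed, the tensors $(v\wedge w)^2$ span the space of algebraic curvature tensors. Their rotational average, which has constant curvature, is therefore interior to the cone they generate. So (1) holds for sufficiently pinched manifolds of every dimension, with no diameter restriction.

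**Corollary C (Chern–Lashof inequality).** *Let $M$ be as in Theorem A or B, and let $\Sigma$ be a closed immersed submanifold with $1\le\dim\Sigma<n$. Let $UN\Sigma$ be its unit normal bundle and $A_\nu$ its shape operators. Then*
$$\int_{UN\Sigma}|\det A_\nu|\ \ge\ 2\,|\mathbb S^{n-1}|.$$

We do not settle (1) for arbitrary Cartan–Hadamard manifolds of dimension $n\ge5$, and we do not treat the equality case.

### Method

We start from the idea of Albuquerque [1]: curvature integrals of hypersurfaces are integrals of fixed invariant forms on the tangent sphere bundle, and are governed by the structure equations of those forms. We extend his top form to $TM$ and complete it to closed forms, following Chern [6] and Mathai–Quillen [16].

These closed forms contain terms of higher order in the curvature, which have no useful sign on the normal bundle of $\Gamma$. We therefore integrate over a different cycle, the graph of the subdifferential of a Perron envelope. As in the Alexandrov–Bakelman–Pucci method, the positive mass then lies on a contact set, where it is bounded by $\mathcal G(\Gamma)$.

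## 2. The forms

Write points of $TM$ as $(x,\xi)$, let $\pi(x,\xi)=x$, and put $u=|\xi|^2/2$. A tangent vector to $TM$ is a pair $(v,w)$ of horizontal and vertical parts in $T_xM$. Put $\omega(v,w)=v$ and $\eta(v,w)=w$.

Orient $M$. In a positive orthonormal frame $e_i$, let $\omega_i,\eta_i$ be the components of $\omega,\eta$. Let $\Omega_{ij}=\pi^*\langle R(\cdot,\cdot)e_j,e_i\rangle$, and let $K_{ij}$ be the sectional curvature of $e_i\wedge e_j$. The canonical form $\theta=\sum\xi_i\omega_i$ satisfies $d\theta=\sum\eta_i\wedge\omega_i$. Also $du=\sum\xi_i\eta_i$.

Omitting wedge signs, define the global $n$-forms
$$\Phi_k=c_k\sum_{s\in S_n}\operatorname{sgn}(s)\,\Omega_{s_1s_2}\cdots\Omega_{s_{2k-1}s_{2k}}\,\eta_{s_{2k+1}}\cdots\eta_{s_n},\qquad c_k=\frac1{2^kk!\,(n-2k)!},$$
with $\Phi_k=0$ for $2k>n$. In polar coordinates on the fibres, $\Phi_0=\eta_1\cdots\eta_n=r^{n-1}dr\wedge\alpha$, where $\alpha$ is the top form of [1]. The case $k=0$ of the next lemma corresponds to the structure equation for $d\alpha$ in [1].

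**Lemma 1** (cf. [6, 16]). *We have $du\wedge\Phi_0=0$ and $d\Phi_k=du\wedge\Phi_{k+1}$. Hence $\sum_k\psi_k(u)\Phi_k$ is closed whenever $\psi_{k+1}'=-\psi_k$ for all $k$.*

*Proof.* The first identity is clear. At a given point choose a frame with vanishing connection forms and $\xi=re_1$. There $d\Omega_{ij}=0$, $d\eta_i=r\Omega_{i1}$ and $du=r\eta_1$. Thus
$$d\Phi_k=(n-2k)c_k\,r\sum_s\operatorname{sgn}(s)\,\Omega_{s_1s_2}\cdots\Omega_{s_{2k-1}s_{2k}}\Omega_{s_{2k+1}1}\,\eta_{s_{2k+2}}\cdots\eta_{s_n}.$$
Terms with $s_{2k+1}=1$ vanish. Terms with $1\in\{s_1,\dots,s_{2k}\}$ cancel in pairs, since $\Omega_{i1}\Omega_{j1}$ is symmetric in $i,j$.

It follows that $d\Phi_k$ and $du\wedge\Phi_{k+1}$ are both multiples of
$$r\eta_1\sum_{s:\,s_{2k+2}=1}\operatorname{sgn}(s)\,\Omega_{s_1s_2}\cdots\Omega_{s_{2k+1}s_{2k+2}}\,\eta_{s_{2k+3}}\cdots\eta_{s_n}.$$
The coefficients are $(n-2k)(n-2k-1)c_k$ and $(2k+2)c_{k+1}$, which are equal. If $2k+2>n$, both sides vanish. ∎

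## 3. Graphs of subdifferentials

We use standard facts about Lipschitz maps: Rademacher's theorem, the area formula, commutation of pullback with $d$, and weak-$*$ continuity of Jacobian minors under uniform convergence with bounded Lipschitz constants.

Let $\mathcal C$ be the set of lower semicontinuous convex functions $f:M\to(-\infty,\infty]$ that are not identically $\infty$. For $f\in\mathcal C$ put
$$\Lambda_f=\{(x,\xi): f(x)<\infty,\ \ f(z)\ge f(x)+\langle\xi,\log_xz\rangle\ \text{ for all }z\in M\}.$$
If $\varphi$ is smooth and $f-\varphi$ has a finite local minimum at $x$, then $(x,\nabla\varphi(x))\in\Lambda_f$, by convexity along geodesics.

For $y\in M$, the function $f+\frac12d(\cdot,y)^2$ has a unique minimizer $p_f(y)$, and the map $p_f$ is 1-Lipschitz (Jost and Mayer; see [2, §2.2]). Moreover, $x=p_f(y)$ if and only if $(x,\log_xy)\in\Lambda_f$. Hence
$$\sigma_f(y)=\bigl(p_f(y),\ \log_{p_f(y)}y\bigr)$$
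is a locally Lipschitz bijection $M\to\Lambda_f$ with inverse $\exp$. This is Minty's parametrization [17].

For an $n$-form $\beta$ on $TM$, define the function $\beta[f]$ almost everywhere on $M$ by $\sigma_f^*\beta=\beta[f]\,\mathrm{vol}$. When discussing a point $y$, we always write $\sigma_f(y)=(x,\xi)$.

**Lemma 2.** *For almost every $y$, the map $\sigma_f$ is differentiable at $y$ and the following holds. There are a positive orthonormal basis $e_i$ of $T_xM$, a positive basis $v_i$ of $T_yM$, and numbers $a_i,b_i\ge0$ with $a_i+b_i=1$, such that*
$$d\sigma_f(v_i)=(b_ie_i,\ a_ie_i).$$

We call such points $y$ *regular*.

*Proof.* For $(x,\xi),(x',\xi')\in\Lambda_f$, let $\bar\xi'$ be the parallel transport of $\xi'$ to $x$ along the geodesic. Then
$$\langle\xi,\log_xx'\rangle\le f(x')-f(x)\le\langle\bar\xi',\log_xx'\rangle.\tag{2}$$
Write $d\sigma_f=(X,Y)$. By (2), $\langle Xv,Yv\rangle\ge0$. Also by (2), $f\circ p_f$ is locally Lipschitz, with differential $\sigma_f^*\theta$. Thus $\sigma_f^*d\theta=0$, so $X^TY$ is symmetric almost everywhere.

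Since $\exp\circ\,\sigma_f=\mathrm{id}$, the map $(X,Y)$ is injective. Therefore $X+Y$ is invertible, and $X(X+Y)^{-1}$ is symmetric with eigenvalues $b_i\in[0,1]$. Take a positive orthonormal eigenbasis $e_i$ and put $v_i=(X+Y)^{-1}e_i$.

It remains to check the orientation. We have $v_i=J_i(1)$, where $J_i$ is the Jacobi field along $\exp_x(t\xi)$ with $J_i(0)=b_ie_i$ and $J_i'(0)=(1-b_i)e_i$. For any values $b_i\in[0,1]$, a nontrivial linear combination $J$ of these fields is nonzero and has $\langle J,J'\rangle(0)\ge0$. As $|J|^2$ is convex, $J(1)\ne0$. So the $J_i(1)$ remain a basis while all $b_i$ are deformed to $0$. At the end they form the positive basis $(d\exp_x)_\xi e_i$. ∎

At a regular point, put $\kappa=1/\mathrm{vol}(v_1,\dots,v_n)>0$. Then
$$\Phi_0[f]=\kappa\prod_ia_i\ge0,\qquad \Phi_1[f]=\kappa\sum_{i<j}K_{ij}\,b_ib_j\prod_{l\ne i,j}a_l\le0.\tag{3}$$

**Lemma 3.** *Let $y$ be regular and put $U=\operatorname{span}\{e_i:b_i>0\}$. Let $\varphi$ be smooth near $x$, with $\varphi(x)=f(x)$ and $\nabla\varphi(x)=\xi$. Suppose that $S=\nabla^2\varphi(x)$ satisfies*
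$$\langle Sw,w\rangle<\sum_{b_i>0}\frac{a_i}{b_i}\,w_i^2\qquad\text{for all }w\in U\setminus\{0\}.$$
*Then $f>\varphi$ in a punctured neighbourhood of $x$.*

*Proof.* Otherwise there are points $x_k$ with $0<r_k=d(x,x_k)\to0$ and $f(x_k)\le\varphi(x_k)$. Minimize $f-\varphi+\chi_k(d(x,\cdot)^2)$ on the closed ball of radius $2r_k$ about $x$. Here $\chi_k$ is smooth and nondecreasing, vanishes on $[0,r_k^2]$, and is so large at $4r_k^2$ that the minimum is interior.

The minimum is at most $0$, and it is attained at some $z_k\ne x$; if it equals $0$, take $z_k=x_k$. Hence $(z_k,\xi_k)\in\Lambda_f$, where
$$\xi_k=\nabla\varphi(z_k)+\lambda_k\log_{z_k}x,\qquad\lambda_k\ge0.$$
With $w_k=\log_xz_k$, this gives $\bar\xi_k=\xi+Sw_k-\lambda_kw_k+o(|w_k|)$. By (2), the $\lambda_k$ are bounded. Pass to a subsequence such that $\lambda_k\to\lambda\ge0$ and $w_k/|w_k|\to w$.

The points $\exp_{z_k}\xi_k$ lie within $O(|w_k|)$ of $y$. Differentiability of $\sigma_f$ at $y$ shows that $(w,Sw-\lambda w)$ lies in the image of $d\sigma_f$. Therefore $w\in U$ and $\sum_{b_i>0}(a_i/b_i)w_i^2=\langle Sw,w\rangle-\lambda$, a contradiction. ∎

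**Lemma 4.** *Suppose $f_j,f\in\mathcal C$ and $f_j\uparrow f$ pointwise. If $\beta$ is a continuous $n$-form with $\beta[f_j]\ge0$ a.e. for all $j$, then $\beta[f]\ge0$ a.e.*

*Proof.* The functions $f_j+\frac12d(\cdot,y)^2$ are lower semicontinuous and coercive, and they increase with $j$. So their minimizers converge to $p_f(y)$. As the maps $p_{f_j}$ are 1-Lipschitz, $\sigma_{f_j}\to\sigma_f$ locally uniformly, with locally bounded Lipschitz constants. Weak continuity of minors finishes the proof. ∎

**Lemma 5.** *Let $f\in\mathcal C$ be infinite outside a ball centred at $o$. Let $\tau$ be a smooth closed $n$-form on $TM$. Assume that $\tau$ vanishes for large $|\xi|$, or that $e^u\tau$ has coefficients polynomial in $\xi$. Then*
$$\int_M\tau[f]=\int_{T_oM}\tau.$$

*Proof.* In the first case, let $p_t(y)$ move along the geodesic from $p_f(y)$ to $o$. The maps $y\mapsto(p_t(y),\log_{p_t(y)}y)$ form a locally Lipschitz homotopy from $\sigma_f$ to $\log_o$. The pullback of $\tau$ has compact support in $[0,1]\times M$, so Stokes' theorem applies.

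In the second case, integrate $\tau$ along the rays $\{t\xi:t\ge1\}$. This gives a form $\gamma$ on $\{\xi\ne0\}$ with $d\gamma=\tau$. Over compact subsets of $M$, both forms decay faster than any power of $|\xi|$. Let $\chi(u)$ be smooth, vanish near $0$, and equal $1$ for $u\ge1$. The first case applies to $\tau-d(\chi\gamma)$.

The form $d(\chi\gamma)$ has integral zero over $T_oM$ and over $\Lambda_f$, by Stokes' theorem with cutoffs, provided $\Lambda_f\cap\{|\xi|\le L\}$ has volume $O(L^n)$. This set is the dilation by $L$ of $\Lambda_{f/L}\cap\{|\xi|\le1\}$. The latter is parametrized by $\sigma_{f/L}$ on a subset of a fixed ball, with Lipschitz constant independent of $L$. The volume bound follows. ∎

## 4. Total curvature and envelopes

Let $Z\subset M$ be nonempty and compact, with closed convex hull $C$. Put
$$N(Z)=\{(x,\xi):x\in Z,\ \langle\xi,\log_xz\rangle\le0\ \text{ for all }z\in C\}.$$
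This is a closed subset of $\Lambda_g$, where $g=0$ on $C$ and $g=\infty$ elsewhere. So it is $n$-rectifiable with locally finite volume.

The set $N(Z)$ is invariant under fibre dilations, under which $\Phi_0$ is homogeneous of degree $n$. Hence there is a number $\mathcal G(Z)$ such that, for all continuous $\psi\ge0$,
$$\int_{N(Z)}\psi(u)\,|\Phi_0|=\mathcal G(Z)\,m(\psi),\qquad m(\psi):=\int_0^\infty\psi(r^2/2)\,r^{n-1}dr.$$
For a convex hypersurface, $N(\Gamma)=\{(x,r\nu):r\ge0\}$ and $|\Phi_0|=r^{n-1}\det(\nabla\nu)\,dr\,d\mathrm{vol}_\Gamma$. The notation therefore agrees with (1).

Under the hypotheses of either theorem we shall prove
$$\mathcal G(Z)\ge|\mathbb S^{n-1}|\qquad\text{for every nonempty compact }Z\subset M.\tag{4}$$

*Deduction of Corollary C.* Let $Z$ be the image of $\Sigma$. The first and second derivative tests show that $N(Z)$ lies in the image of the set $N^+$ of normal vectors $\xi$ with $\langle\mathrm{II},\xi\rangle\le0$. On the normal bundle, $|\Phi_0|$ has density $|\det A_\xi|$. By (4) and the area formula, the unit vectors in $N^+$ contribute at least $|\mathbb S^{n-1}|$ to the integral. So do those in $-N^+$, and $A_\nu=0$ on the overlap. ∎

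### Envelopes

Both proofs of (4) use a nonempty family $\mathcal F$ of convex functions $M\to\mathbb R$ that are negative on $Z$. The family will be directed: any two members lie below a third.

Put $f=\sup\mathcal F$. Then $f\in\mathcal C$ and $f\le0$ on $C$. By Lindelöf's theorem there are $f_j\in\mathcal F$ with $f_j\uparrow f$. Define the *contact set*
$$E=\{y\in M:\ p_f(y)\in Z,\ f(p_f(y))=0\}.$$
For $y\in E$ and $z\in C$ we have $\langle\xi,\log_xz\rangle\le f(z)\le0$. Thus $\sigma_f$ maps $E$ injectively into $N(Z)$, and
$$\int_E(\psi(u)\Phi_0)[f]\le\mathcal G(Z)\,m(\psi).\tag{5}$$

Now let $y\notin E$ be regular, and let $\varphi$ be as in Lemma 3. For every sufficiently small closed ball $B$ about $x$ there are $j$ and $\varepsilon>0$ such that
$$f_j>\varphi+2\varepsilon\ \text{ on }\partial B,\qquad\varphi+2\varepsilon<0\ \text{ on }B\cap Z.\tag{6}$$
For the first inequality, note that the increasing open sets $\{f_j>\varphi\}$ cover the compact set $\partial B$. For the second, note that either $x\notin Z$ or $\varphi(x)=f(x)<0$.

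## 5. Proof of Theorem A

Let $n=4$. Let $\mathcal F$ consist of all convex functions $\varphi:M\to\mathbb R$ such that
$$\varphi<0\ \text{ on }Z,\qquad|\nabla\varphi|\ge1\ \text{ almost everywhere}.$$
This family is closed under finite maxima. If $Z$ lies in the open ball $B(o,\rho)$, then $t(d(o,\cdot)-\rho)\in\mathcal F$ for all $t\ge1$. Hence $f=\sup\mathcal F$ is infinite outside the closed ball.

**Step 1: $\Phi_0[f]=0$ almost everywhere on $\{y\notin E:|\xi|>1\}$.**

Suppose this fails at a regular point $y$. By (3), all $a_i>0$. Choose a smooth $\varphi$ with $\varphi(x)=f(x)$, $\nabla\varphi(x)=\xi$ and $\nabla^2\varphi(x)=\delta I$, where $0<\delta<\min a_i$. Since $b_i\le1$, Lemma 3 applies.

On a small ball $B$ about $x$, the function $\varphi$ is convex and $|\nabla\varphi|>1$. Take $j$ and $\varepsilon$ as in (6). The function equal to $\max(f_j,\varphi+\varepsilon)$ on $B$ and to $f_j$ elsewhere belongs to $\mathcal F$. It exceeds $f$ at $x$, a contradiction.

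**Step 2: $\Phi_2[f]=0$ almost everywhere on $\{y:|\xi|<1\}$.**

At a point where $f_j$ is differentiable, its only subgradient is $\nabla f_j$. Hence $p_{f_j}$ maps $\sigma_{f_j}^{-1}\{|\xi|<1\}$ into a null set. By the area formula, its Jacobian $(\pi^*\mathrm{vol})[f_j]$ vanishes almost everywhere there.

Apply Lemma 4 to the two forms $\pm(1-|\xi|)_+\,\pi^*\mathrm{vol}$. It follows that $(\pi^*\mathrm{vol})[f]=0$ almost everywhere on $\{|\xi|<1\}$. Because $n=4$, the form $\Phi_2$ is a function on $M$ times $\pi^*\mathrm{vol}$. This proves the claim.

**Step 3: integration.**

Let $0<h<1$. Choose a smooth $\psi_0\ge0$ supported in $(\frac12,\frac12+h)$, with $\int\psi_0=1$. Put
$$\psi_1(u)=\int_u^\infty\psi_0,\qquad\psi_2(u)=\int_u^\infty\psi_1.$$
Then $\psi_1\ge0$, and $0\le\psi_2(u)\le h$ for $u\ge\frac12$. Also $m(\psi_0)=\int2u\,\psi_0(u)\,du\ge1$.

By Lemmas 1 and 5,
$$|\mathbb S^3|\,m(\psi_0)=\int_M(\psi_0\Phi_0)[f]+\int_M(\psi_1\Phi_1)[f]+\int_M(\psi_2\Phi_2)[f].$$
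The first integral is at most $\mathcal G(Z)\,m(\psi_0)$, by Step 1 and (5). The second is nonpositive, by (3). By Step 2, the third is at most $c\,h$, where
$$c=\int_{\{y:\,|\xi|\le2\}}\bigl|\Phi_2[f]\bigr|.$$
This constant is independent of $h$. It is finite because the domain of integration is compact and $\sigma_f$ is locally Lipschitz.

Thus $|\mathbb S^3|\le\mathcal G(Z)+c\,h$. Letting $h\to0$ proves (4), and with it Theorem A. ∎

## 6. A criterion in all dimensions

We use the following theorem of Gårding [8]. Let $Q$ be a real homogeneous polynomial of degree $n$ with $Q(e)>0$, such that $t\mapsto Q(v+te)$ has only real roots for every real $v$. Then $\{v:Q(v+te)>0\text{ for all }t\ge0\}$ is an open convex cone, and $Q^{1/n}$ is concave on it.

Let $\Psi$ be a smooth real $n$-form on $TM$ with coefficients polynomial in $\xi$. For a symmetric endomorphism $A$ of $T_xM$, put
$$P_x(\xi,A)=\Psi_{(x,\xi)}\bigl((e_1,Ae_1),\dots,(e_n,Ae_n)\bigr).$$
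Call $(\xi,A)$ *admissible* if $P_x(\xi,A+tI)>0$ for all $t\ge0$. Call a smooth function $\varphi$ admissible if $(\nabla\varphi,\nabla^2\varphi)$ is admissible at every point.

**Proposition 6.** *Suppose that $e^{-u}\Psi$ is closed. Suppose also that $P_x(\xi,A)=Q_x(1,\xi,A)$, where $Q_x(z,\xi,A)$ is a homogeneous polynomial of degree $n$, and that:*

1. *$Q_x(0,0,A)=\det A$;*
2. *$Q_x(-z,-\xi,A)=Q_x(z,\xi,A)$;*
3. *$t\mapsto Q_x(z,\xi,A+tI)$ has only real roots, for all real $z,\xi$ and symmetric $A$;*
4. *there is a smooth $\varphi_0$, tending to $+\infty$ at infinity, such that $t\varphi_0$ is admissible for all $t\ge1$.*

*Then inequality (4) holds.*

*Proof.* **Admissible pairs.** Apply Gårding's theorem with $e=(0,0,I)$. The resulting cone contains $(0,0,A)$ exactly when $A>0$. So the admissible pairs at $x$ form a convex set, which is preserved by adding positive semidefinite matrices to $A$.

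If $(\xi,A)$ is admissible, then the cone contains $(1,\xi,A)$, $(-1,-\xi,A)$, and their midpoint $(0,0,A)$. By concavity,
$$A>0,\qquad0<P_x(\xi,A)\le\det A.\tag{7}$$
The polynomial $P_x(\xi,A+tI)$ is monic in $t$ and has real roots. Hence $(\xi,A)$ is admissible exactly when all its coefficients are positive. In particular, admissibility is an open condition in $(x,\xi,A)$.

**The envelope.** Let $\mathcal F$ consist of the admissible functions on $M$ that are negative on $Z$. They are convex by (7). After subtracting a constant from $\varphi_0$, we have $t\varphi_0\in\mathcal F$ for all $t\ge1$. So $f=\sup\mathcal F$ is infinite outside a ball.

Let $\max_\delta$ be a regularized maximum of two variables. It is smooth, convex, nondecreasing, and commutes with adding a common constant. It lies between $\max$ and $\max+\delta$, and equals $\max$ when the arguments differ by at least $\delta$.

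The gradient of $\max_\delta(\varphi_1,\varphi_2)$ is a convex combination of the two gradients. Its Hessian is the same combination of the two Hessians, plus a positive semidefinite term. So $\max_\delta$ preserves admissibility. Taking $\delta$ small shows that $\mathcal F$ is directed.

Substitute $\eta+t\omega$ for $\eta$ in $\Psi$, and write the result as $\sum_lt^l\Psi_l$. This is the mirror-map construction that generates the forms of [1]. Admissibility of the $f_j$ and (7) give $\Psi_l[f_j]\ge0$ and $(\Phi_0-\Psi)[f_j]\ge0$. By Lemma 4, almost everywhere,
$$\Psi_l[f]\ge0\ \text{ for all }l,\qquad0\le\Psi[f]\le\Phi_0[f].\tag{8}$$

**No mass off the contact set.** We claim that $\Psi[f]=0$ almost everywhere outside $E$. Suppose that $y\notin E$ is regular, satisfies (8), and has $\Psi[f](y)>0$. Arrange that $b_i>0$ exactly for $i\le k$, and put $\lambda_i=a_i/b_i$ for these $i$.

The polynomial $P_x(\xi,\operatorname{diag}(s_1,\dots,s_n))$ is affine in each $s_i$, and the coefficient of $s_1\cdots s_n$ is $1$. Let $F(s_1,\dots,s_k)$ be the coefficient of $s_{k+1}\cdots s_n$. Then $q(t)=F(\lambda_1+t,\dots,\lambda_k+t)$ is monic of degree $k$, and
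$$\sum_lt^l\,\Psi_l[f](y)=\kappa\,b_1\cdots b_k\,q(t).$$
By (8), $q>0$ on $[0,\infty)$. So there are $h,c>0$ such that $q(t-h)\ge c(1+t)^k$ for all $t\ge0$.

Put $S=\operatorname{diag}(\lambda_1-h,\dots,\lambda_k-h,L,\dots,L)$. Uniformly in $t\ge0$ and $L\ge1$,
$$P_x(\xi,S+tI)=(L+t)^{n-k}\Bigl(q(t-h)+O\bigl((1+t)^k/L\bigr)\Bigr).$$
Thus $(\xi,S)$ is admissible for large $L$.

Choose a smooth $\varphi$ with value $f(x)$, gradient $\xi$ and Hessian $S$ at $x$. It satisfies the hypothesis of Lemma 3, and it is admissible on a small ball $B$ about $x$. Take $j$ and $\varepsilon$ as in (6). For small $\delta$, the function equal to $\max_\delta(f_j,\varphi+\varepsilon)$ on $B$ and to $f_j$ elsewhere belongs to $\mathcal F$. It exceeds $f$ at $x$. This contradiction proves the claim.

**Integration.** By hypothesis 1, $\Psi$ and $\Phi_0$ have the same restriction to each fibre. Lemma 5, the claim, (8) and (5) give
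$$|\mathbb S^{n-1}|\,m(e^{-u})=\int_E(e^{-u}\Psi)[f]\le\int_E(e^{-u}\Phi_0)[f]\le\mathcal G(Z)\,m(e^{-u}).\qquad∎$$

## 7. Proof of Theorem B

### 7.1 An algebraic lemma

Let $R$ be an algebraic curvature tensor on $\mathbb R^n$, and let $W$ be a complex $n\times n$ matrix. In $\sum_k\Phi_k$, use the curvature forms of $R$ and substitute $\eta=W\omega$. Write the result as $D_R(W)\,\omega_1\cdots\omega_n$.

For diagonal $R$ and $W$, this is the matching polynomial of Heilmann and Lieb [13]. The proof below uses the argument of Lieb and Sokal [15].

**Lemma 7.** *If $R$ satisfies (D), then $D_R(W^T)=D_R(W)$, and $D_R$ has no zero on the set $\mathcal U=\{W:(W-W^*)/2i>0\}$.*

*Proof.* We use induction on the number of terms in (D). For $R=0$ we have $D_R=\det$, and both statements hold.

Suppose $R$ is obtained from $R'$ by adding one term. In a suitable orthonormal basis, $\Omega_{12}=\Omega_{12}'-c\,\omega_1\omega_2$ with $c>0$, and the other $\Omega_{ij}$ with $i<j$ are unchanged.

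In $\sum_k\Phi_k$, the terms containing $\Omega_{12}$ add up to $\Omega_{12}\Theta$, where $\Theta$ is the analogous sum in the indices $3,\dots,n$. The terms containing both $\eta_1$ and $\eta_2$ add up to $\eta_1\eta_2\Theta$. Therefore
$$D_R=(1-c\,\partial_{W_{11}}\partial_{W_{22}})D_{R'}.$$
This proves invariance under transposition.

Fix $W\in\mathcal U$. With $E_{ii}$ the diagonal matrix units, write
$$D_{R'}(W+sE_{11}+tE_{22})=\alpha+\beta s+\gamma t+\delta st.$$
This is nonzero when $\operatorname{Im}s,\operatorname{Im}t\ge0$. Suppose that $D_R(W)=\alpha-c\delta=0$. Then $\delta\ne0$.

The polynomial $\partial_{W_{22}}D_{R'}$ is the locally uniform limit, as $L\to+\infty$, of the functions $D_{R'}(\cdot+iLE_{22})/(iL)$. These have no zero on $\mathcal U$. The limit is not identically zero, because $\delta\neq0$. By Hurwitz's theorem it has no zero on $\mathcal U$.

Thus $\gamma+\delta s\ne0$ for $\operatorname{Im}s\ge0$, which gives $\operatorname{Im}(\gamma/\delta)>0$. Similarly, $\alpha+\gamma t\ne0$ for $\operatorname{Im}t\ge0$ gives $\operatorname{Im}(\alpha/\gamma)>0$. A product of two numbers in the open upper half-plane is never a positive real number. This contradicts $\alpha/\delta=c$. ∎

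### 7.2 Enlarging the symmetric factor

Let $M^n$ be a complete totally geodesic submanifold of a Cartan–Hadamard manifold $\hat M$, and let $Z\subset M$ be compact. Computed in $\hat M$, the set $N(Z)$ consists of the vectors $\xi+\xi'$, where $\xi$ belongs to the original $N(Z)$ and $\xi'\perp TM$.

The splitting $TM\oplus TM^\perp$ is parallel along $M$. So over $M$, the form $\Phi_0$ of $\hat M$ is the product of the vertical volume forms of the two summands. By Fubini's theorem, the quantity
$$\mathcal G(Z)/|\mathbb S^{n-1}|=(2\pi)^{-n/2}\int_{N(Z)}e^{-u}|\Phi_0|$$
is unchanged on passing from $M$ to $\hat M$.

Every irreducible symmetric space of noncompact type embeds totally geodesically, up to scale, in some $SL_N(\mathbb R)/SO(N)$ [7, §2.6], and hence in $GL_N(\mathbb C)/U(N)$. We may therefore assume that $M_1$ is a product of a Euclidean space and rescaled spaces $GL_N(\mathbb C)/U(N)$.

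The tangent space of $GL_N(\mathbb C)/U(N)$ consists of the Hermitian matrices. It carries the invariant Lie bracket $[X,Y]=i(XY-YX)$. Use the zero bracket on the Euclidean factor. Then $TM_1$ has a parallel Lie bracket, each $\operatorname{ad}_X$ is skew-symmetric, and the curvature formula for symmetric spaces reads
$$R^{M_1}(X,Y)=\operatorname{ad}_{[X,Y]}.\tag{9}$$

### 7.3 The closed form

Let $n_1=\dim M_1$. By (9), the connection $\nabla_X+i\operatorname{ad}_X$ on $TM_1\otimes\mathbb C$ is flat. It preserves the volume form and the complex bilinear extension of the metric. Choose a global parallel orthonormal frame of determinant one, and let $w_1,\dots,w_{n_1}$ be the components of $\xi$ in this frame.

On $TM_1$, the covariant differential of $\xi$ for this connection is $\zeta=\eta+i[\omega,\xi]$. Hence
$$e^{-u}\,\zeta_1\cdots\zeta_{n_1}=e^{-\frac12\sum w_j^2}\,dw_1\cdots dw_{n_1}.$$
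The right side is the pullback of a holomorphic form of top degree on $\mathbb C^{n_1}$, so it is closed.

On $TM=TM_1\times TM_2$, put
$$\Psi=\operatorname{Re}(\zeta_1\cdots\zeta_{n_1})\wedge\sum_k\Phi_k^{M_2}.$$
By the preceding paragraph and Lemma 1, $e^{-u}\Psi$ is closed.

Let $R$ be the curvature tensor of $M_2$, extended by zero to $T_xM$. Extend the bracket by zero as well, and put $T_\xi v=i[v,\xi]$. The matrix $T_\xi$ is Hermitian, and $T_\xi^T=T_{-\xi}$.

By Lemma 7, $D_R$ is invariant under transposition. Since it has real coefficients, it is real on Hermitian matrices. Consequently $P_x(\xi,A)=D_R(A+T_\xi)$. Put
$$Q_x(z,\xi,A)=D_{z^2R}(A+T_\xi).$$
This is a real homogeneous polynomial of degree $n$. We check the four hypotheses of Proposition 6.

Hypothesis 1 is immediate, and hypothesis 2 follows by transposition. For $\operatorname{Im}t>0$, the matrix $A+T_\xi+tI$ lies in $\mathcal U$. So Lemma 7, applied to $z^2R$, gives hypothesis 3.

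For hypothesis 4, note that for block-diagonal $A=A_1\oplus A_2$ the polynomial $P_x$ is the product of the corresponding polynomials of the two factors. It suffices to find a suitable function on each factor and add them.

On $M_1$, take $\varphi_1=\frac12d(o_1,\cdot)^2$, and put $\xi=\nabla\varphi_1$. By (9), the Jacobi operator $R^{M_1}(\cdot,\xi)\xi$ equals $-T_\xi^2$. Since the curvature is parallel, the Jacobi equation gives $\nabla^2\varphi_1=T_\xi\coth T_\xi$. The function $s\coth s+s$, with value $1$ at $s=0$, is positive on $\mathbb R$. Thus $\nabla^2\varphi_1+T_\xi>0$, and every positive multiple of $\varphi_1$ is admissible.

On $M_2$, the polynomial does not depend on $\xi$. There is therefore a continuous function $c(x)>0$ such that every $A_2\ge c(x)I$ is admissible. Take $\varphi_2=H(\frac12d(o_2,\cdot)^2)$, with $H$ smooth, convex and increasing. Hessian comparison gives $\nabla^2\varphi_2\ge H'\,I$. If $H'$ is large enough and grows fast enough, then $t\varphi_2$ is admissible for all $t\ge1$.

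Proposition 6 now gives (4), and Theorem B follows. ∎
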